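# A polylogarithmic additive gap to the fluid bound in flexible job shops

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a flexible job shop with $m$ machines, $R$ job types, at most $H$ operations per job, and processing times at most $p$. We prove that, for all multiplicities, the optimal makespan exceeds the fluid lower bound by $O\big(H^2\log^{3/2}(2H\min\{m,R\})\big)\,p$. Earlier multiplicity-free bounds are polynomial in $m$ or in $R$. The main ingredient is a new Steinitz theorem: any number of vectors in the Euclidean unit ball of $\mathbb R^d$ with sum zero can be ordered so that all partial sums have maximum norm $O(\log^{3/2}2d)$. We also attain the fluid bound exactly by periodic schedules whose flow times are bounded independently of the period, and we determine the worst-case gap for permutation flow shops up to a logarithmic factor.

## 1. Introduction

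### The model

There are $m$ machines and $R$ job types. Type $i$ has $\nu_i$ copies, each a chain of at most $H$ operations. Operation $h$ of type $i$ is processed without preemption on one eligible machine $M$, taking time $p_{i,h}(M)\in(0,p]$. Let $C^*_{\max}(\nu)$ be the optimal makespan.

The *fluid bound* $\rho_F(\nu)\le C^*_{\max}(\nu)$ is the least $\rho$ for which some $x\ge0$, supported on eligible machines, satisfies
$$\sum_M x_{i,h,M}=\nu_i\quad\text{for all }(i,h),\qquad \sum_{i,h}p_{i,h}(M)\,x_{i,h,M}\le\rho\quad\text{for all }M. \tag{1}$$

Let $\kappa\le H$ be the largest number of operations of one job for which a single machine is eligible. In a job shop without revisits, $\kappa=1$. All implied constants below are absolute.

### Previous results

Zheng, Qu, Cai and Mao [20] prove that $\rho_F(b)$ is attained by a periodic schedule of period $y\rho_F(b)$, where $y$ is a common denominator of an optimal allocation. A job may stay in the shop for up to $H$ periods. They deduce that $C^*_{\max}-\rho_F\le\Gamma_{b,r}$ along each ray $\nu=qb+r$. Their constant depends on $b$, $r$ and $y$. Even for a single operation with processing times $p-1$ and $p$ on two machines, it is of order $p^2$.

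The best bounds we know that hold for all multiplicities are the following.

- For fixed routes, Bertsimas and Sethuraman [5] obtain the gap $(R+2)Hp$.
- Sevastyanov [17] obtains $O(mH^3)p$ by pipelining the jobs in an order given by the Steinitz lemma. Rounding the machine assignment extends this to flexible shops [12, 14].
- OpenAI recently proved the Euclidean Steinitz bound $O(\sqrt d)$; see the account in [11]. Inserting it into Sevastyanov's argument gives $O(\sqrt m\,H^3)p$.

The dependence on $m$ comes from controlling partial sums of $n$ Euclidean unit vectors in $\mathbb R^d$ in the maximum norm. For this problem the known bounds are $O(\sqrt d)$, as above, and Banaszczyk's $O(\sqrt{\log(dn)})$ [4]. The latter is unbounded as the multiplicities grow. The recent solution of the Komlós conjecture by Guo, Fang and Lu controls only a final signed sum, and Kintali showed that its fixed-order prefix version is false (see [11]).

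### New results

For a sufficiently large absolute constant $C$, put
$$\Gamma(k)=C\,H\sqrt{\kappa H}\,\log^{3/2}(2kH)\;p .$$

**Theorem 1.**

(a) For every flexible job shop and every $\nu\in\mathbb N_0^R$,
$$C^*_{\max}(\nu)\le\rho_F(\nu)+\Gamma(\min\{m,R\}).$$

(b) Let $b\in\mathbb N_0^R$ be nonzero and let $x$ be a rational optimal allocation for $b$. Let $y$ be an integer such that $yx$ is integral and $y\rho_F(b)\ge\Gamma(m)$. There is a periodic schedule of period $y\rho_F(b)$ that admits $yb$ jobs per period, has machine counts $yx$, and completes every job within time $\Gamma(m)$ of its start.

Part (a) replaces the polynomial dependence on $m$ or $R$ by a polylogarithmic one. Up to logarithms, it also lowers $H^3$ to $H^2$, and to $H^{3/2}$ when $\kappa=O(1)$. Both parts rest on the next theorem.

**Theorem 2.** Let $v_1,\dots,v_n\in\mathbb R^d$ satisfy $\|v_j\|_2\le1$. There are times $\tau_j\in(0,1)$, no four of them equal, such that
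$$\Big\|\sum_{j}\big(\mathbf 1[\tau_j\le t]-t\big)v_j\Big\|_\infty=O(\log^{3/2}2d)\qquad\text{for all }t\in[0,1].$$

If $\sum_jv_j=0$, sorting by $\tau_j$ makes all partial sums $O(\log^{3/2}2d)$ in the maximum norm. By scaling, the Steinitz constant of $\ell_\infty^d$ is $O(\sqrt d\log^{3/2}2d)$. The classical bound is $d$ [10], and the conjectured order is $\sqrt d$.

In a *flow shop*, every job visits machines $1,\dots,m$ in this order. A *permutation schedule* uses the same job order on all machines. Let $g(m)$ be the supremum, over flow shops, of the best permutation makespan minus the maximum machine load, divided by $p$. The classical bound is $g(m)=O(m^2)$ [17, 18].

**Theorem 3.** As $m\to\infty$, we have $g(m)=\Omega(m^{3/2})$ and $g(m)=O(m^{3/2}\log^{3/2}m)$.

These are existence results with unoptimized constants, and we do not claim a polynomial-time algorithm. The bound of [5] remains better for fixed routes when $R$ is small compared with $\sqrt{\kappa H}$, up to logarithms. Identical jobs with equal processing times on $H$ distinct machines have gap $(H-1)p$. We do not determine the exact order of the gap for unrestricted schedules.

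## 2. Tools

We use three published results.

**(GS)** [10] For any norm on $\mathbb R^k$, vectors of norm at most $1$ with sum zero can be ordered so that all partial sums have norm at most $k$.

**(B)** [3, 4] There is an absolute constant $c_0$ with the following property. Let $\|u_1\|_2,\dots,\|u_n\|_2\le1$, let $\mathcal K$ be a symmetric convex body, and let $\gamma$ be the standard Gaussian measure. If $\gamma(\mathcal K)\ge\frac12$, some signed sum $\sum_j\pm u_j$ lies in $c_0\mathcal K$. If $\gamma(\mathcal K)\ge1-\frac1{2n}$, the signs can be chosen so that all partial sums lie in $c_0\mathcal K$.

**(LST)** [14] Suppose tasks are assigned fractionally to unrelated machines with loads at most $\rho$, using only processing times at most $p$. Then there is an integral assignment, within the same support, with loads at most $\rho+p$.

The next lemma combines (B) with the standard arguments of Lovász–Spencer–Vesztergombi [15] and Chobanyan [9].

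**Lemma 4.** Let $\|x\|_*=\max_{f\in\mathcal F}|\langle f,x\rangle|$, where $\mathcal F$ consists of at most $N$ vectors of Euclidean norm at most $1$.

(a) Let $X_1,\dots,X_n$ be finitely supported random vectors with $\|X_j\|_2\le1$. There are $x_j\in\operatorname{supp}X_j$ with $\|\sum_j(x_j-\mathbb EX_j)\|_*=O(\sqrt{\log 2N})$.

(b) Any $u_1,\dots,u_n$ with $\|u_j\|_2\le1$ can be reordered so that $\|\sum_{j\le k}u_j-\frac kn\sum_ju_j\|_*=O(\sqrt{\log 2Nn})$ for all $k$.

*Proof.* We have $\gamma\{\|x\|_*>s\}\le2Ne^{-s^2/2}$. We apply (B) to $\{\|x\|_*\le s\}$, intersected with a large ball.

(a) Suppose first that all probabilities are multiples of $2^{-r}$, with $r\ge1$. For each $j$, an even number of values of $X_j$ have probability equal to an odd multiple of $2^{-r}$. Pair these values. Sign the differences of all the pairs by (B), and move mass $2^{-r}$ within each pair in the direction of its sign.

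All probabilities are now multiples of $2^{-r+1}$, and no support has grown. The total expectation has moved by $2^{-r}O(\sqrt{\log2N})$ in $\|\cdot\|_*$. Iterate and sum the geometric series. General probabilities follow by approximation, since there are finitely many selections.

(b) Subtract the mean, so that the vectors have sum zero and Euclidean norm at most $2$. Take an order minimizing the largest seminorm $\mu$ of a partial sum. By (B), choose signs whose signed partial sums have seminorm at most $s=O(\sqrt{\log2Nn})$.

List the positively signed vectors in order, followed by the negatively signed vectors in reverse order. Up to sign, each new partial sum is half the sum or difference of an old partial sum and a signed partial sum. Hence $\mu\le(\mu+s)/2$, so $\mu\le s$. ∎

## 3. Proof of Theorem 2

We sort the vectors into polynomially many *lanes*. Short lanes are timed first, while longer lanes are used to correct the error. At each stage, a time interval contains only $d^{O(1)}$ vectors that need ordering, so Lemma 4 applies with no dependence on $n$. A potential function shows that the errors of the different stages do not add up.

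Correction along nested subspaces is in the spirit of Babai's nearest-plane method [2]. A recursion that compensates earlier errors is used for open shops in [8].

By adding zero coordinates, assume that $d$ exceeds a large absolute constant. Put
$$\varepsilon=2^{-d},\qquad W=d^4,\qquad Q=d^8 .$$

### 3.1 Lanes

We use maximum-volume bases, also known as barycentric spanners [1]. While some input vectors remain, form a *block* as follows.

1. From the remaining input vectors and $\varepsilon e_1,\dots,\varepsilon e_d$, choose a basis of maximum absolute determinant.
2. Put this basis in the block. Each $\varepsilon e_i$ that is used enters as a fresh copy, called a *dummy*.
3. Add one more remaining input vector, if there is one.

Every block uses an input vector, so the process ends. Until §3.5 we treat the dummies as additional vectors $v_j$.

The absolute determinants are nonincreasing and lie in $[2^{-d^2},1]$. A *lane* consists of all blocks whose absolute determinants lie in one interval $(2^{-k-1},2^{-k}]$, with $k$ an integer. There are at most $d^2+1$ lanes. We write $n_\Lambda$ for the number of blocks of a lane $\Lambda$, and $j\in\Lambda$ if $v_j$ lies in one of them.

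If $B$ is the basis matrix of any block of $\Lambda$, then
$$\|B^{-1}v_j\|_\infty\le2\qquad(j\in\Lambda). \tag{2}$$
Indeed, replacing a column of $B$ by $v_j$ gives a matrix that is singular or was a candidate when the first block of $\Lambda$ was formed. So (2) follows from Cramer's rule.

Fix one block basis $B_\Lambda$ in each lane and put $b_j=B_\Lambda^{-1}v_j$ for $j\in\Lambda$. Let $\chi_j=v_j/\varepsilon$ for dummies and $\chi_j=0$ otherwise. The sum of $(b_j,\chi_j)\in\mathbb R^{2d}$ over a block has maximum norm at most $2(d+1)\le3d$. Apply (GS) to these block sums minus their mean. This numbers the blocks so that the union $\Lambda[k]$ of the first $k$ blocks satisfies
$$\Big\|\sum_{j\in\Lambda}\Big(\mathbf 1[j\in\Lambda[k]]-\frac k{n_\Lambda}\Big)(b_j,\chi_j)\Big\|_\infty\le12d^2\qquad(0\le k\le n_\Lambda). \tag{3}$$

Give each lane $d$ new *private coordinates*. For $j\in\Lambda$, let $a_j$ equal $v_j$ in the original coordinates, $b_j/d$ in the private coordinates of $\Lambda$, and zero elsewhere. Then $a_j\in\mathbb R^D$ with $D\le d(d^2+2)$, and $\|a_j\|_2\le2$.

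Let $U_\Lambda=\operatorname{span}\{a_j:j\in\Lambda\}$. Since $v_j=B_\Lambda b_j$, an element of $U_\Lambda$ is determined by its private coordinates.

Call $x\in[0,1]^\Lambda$ *$t$-regular* if it equals $1$ on all blocks numbered at most $tn_\Lambda-W$, and $0$ on all blocks numbered above $tn_\Lambda+W$. We identify sets with their indicator vectors. For $S,S'\subseteq\Lambda$, the definition gives
$$S\text{ is }t\text{-regular},\quad S'\text{ is }t'\text{-regular},\quad (t'-t)n_\Lambda\ge2W\quad\Longrightarrow\quad S\subseteq S'. \tag{4}$$

**Lemma 5.** Let $W\le tn_\Lambda\le n_\Lambda-W$. Suppose $u\in U_\Lambda$ has all private coordinates in $[-d,d]$. Then $u=\sum_{j\in\Lambda}(x_j-t)a_j$ for some $t$-regular $x\in[0,1]^\Lambda$.

*Proof.* It suffices to solve $\sum_j(x_j-t)b_j=y$ for a given $y$ with $\|y\|_\infty\le d^2$. Let $k=\lfloor tn_\Lambda\rfloor$, and let $x^0$ be the average of the indicators of $\Lambda[k-W]$ and $\Lambda[k+W]$. By (3), the vector $y^0=\sum_j(x^0_j-t)b_j$ has maximum norm at most $12d^2+3d\le13d^2$.

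There are $2W$ blocks on which $x^0=\frac12$. In such a block, with basis $B$, the corresponding vectors $b_j$ form the matrix $B_\Lambda^{-1}B$. By (2), its inverse has entries in $[-2,2]$. So $(y-y^0)/(2W)$ is a combination of these $b_j$ with coefficients of absolute value at most
$$\frac{2d\cdot14d^2}{2W}\le\frac12 .$$
Add these coefficients to $x^0$ in each of the $2W$ blocks. ∎

### 3.2 Levels

The *scale* of a lane is $\lfloor\log_Qn_\Lambda\rfloor$. Split the lanes into three families according to their scale modulo $3$. Until §3.5 we work with one nonempty family.

Let its distinct scales be $s_1<\dots<s_L$, so that $s_{l+1}\ge s_l+3$. Lanes of scale $s_l$, and their vectors, have *level* $l$. Let $J$ index all vectors of the family. For $S\subseteq J$, define the *error*
$$E(t,S)=\sum_{j\in J}(\mathbf 1[j\in S]-t)a_j .$$
Put $\delta_l=2WQ^{-s_l}$ and $\delta_{L+1}=0$. Every lane of level at least $l$ satisfies $\delta_ln_\Lambda\ge2W$.

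Let $V_l$ be the sum of the spaces $U_\Lambda$ of level at least $l$. Thus
$$V_0=V_1\supseteq V_2\supseteq\dots\supseteq V_{L+1}=\{0\}.$$
Let $P_l$ be the orthogonal projection onto $V_l$, and put $q_l(i)=\|P_le_i\|_2^2\in[0,1]$.

Define $\|\cdot\|_*$ using the unit vectors in the directions of the nonzero vectors $(P_l-P_k)e_i$, for $0\le l<k\le L+1$ and $i\le D$. Since $P_l-P_k$ is an orthogonal projection,
$$\big|\big((P_l-P_k)g\big)_i\big|\le\|g\|_*\sqrt{q_l(i)-q_k(i)}\qquad(g\in\mathbb R^D). \tag{5}$$

There are $d^{O(1)}$ such directions. By Lemma 4, there is $\sigma=O(\sqrt{\log d})$, with $\sigma\ge2$, for which the following hold.

**(R)** Any fractional selection of the $a_j$ can be rounded to a set, keeping its integral coordinates, so that its sum changes by at most $\sigma$ in $\|\cdot\|_*$.

**(O)** Any $N<Q^2$ of the $a_j$ can be ordered as $a_{j_1},\dots,a_{j_N}$ so that
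$$\Big\|\sum_{k\le r}a_{j_k}-\frac rN\sum_{k\le N}a_{j_k}\Big\|_*\le\sigma-2\qquad(0\le r\le N).$$

### 3.3 The potential

Put $\lambda=1/(6\sigma)$. For $1\le l\le L+1$, define
$$F_l(z)=\sum_{i=1}^De^{(q_{l-1}(i)+q_l(i))/4}\cosh(\lambda z_i),\qquad G_l=\{z:F_l(z)\le2D\}+V_l .$$
Each $G_l$ is convex. The *$l$-center* of $z$ is the unique minimizer $c$ of $F_l$ on $z+V_l$. It satisfies $\nabla F_l(c)\perp V_l$. If $z\in G_l$, it also satisfies $F_l(c)\le2D$.

**Lemma 6.** Let $1\le l<k\le L+1$, and let $c$ be the $l$-center of a point of $G_l$. Suppose that
$$g\in V_{l-1},\qquad\|g\|_*\le3\sigma,\qquad\langle\nabla F_l(c),g\rangle\le0 .$$
Then $c+g\in G_k$.

*Proof.* Let $\xi=g-P_kg=(P_{l-1}-P_k)g$. Since $P_kg\in V_l$, we have $\langle\nabla F_l(c),\xi\rangle\le0$. By (5),
$$(\lambda\xi_i)^2\le\frac{q_{l-1}(i)-q_k(i)}4\le\frac14 .$$

For $|y|\le\frac12$ we have $e^y\le e^{y^2}(1+y)$, an inequality familiar from second-order regret bounds [7]. Applying it to $y$ and to $-y$ gives
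$$\cosh(w+y)\le e^{y^2}(\cosh w+y\sinh w),$$
and the last factor is positive. Since $q_{k-1}\le q_l$, we obtain
$$\begin{aligned}
F_k(c+\xi)&\le\sum_ie^{(q_{l-1}(i)+q_{k-1}(i))/4}\big(\cosh\lambda c_i+\lambda\xi_i\sinh\lambda c_i\big)\\
&\le F_l(c)+\langle\nabla F_l(c),\xi\rangle\le2D .
\end{aligned}$$
Finally, $c+g\in c+\xi+V_k$. ∎

Call $z$ *$l$-safe* if
$$z+h\in G_k\quad\text{whenever }l\le k\le L+1,\ \ h\in V_l,\ \ \|h\|_*\le\sigma .$$
The $l$-safe points form a convex subset of $G_l$. For $l\le L$, an $l$-safe point is $(l+1)$-safe. Every safe point lies in $G_{L+1}=\{F_{L+1}\le2D\}$, and therefore satisfies
$$\|z\|_\infty\le K:=6\sigma\ln(4D)=O(\log^{3/2}d). \tag{6}$$
As $d$ is large, $K\le d$.

The origin is its own $1$-center, and $F_1(0)\le e^{1/2}D\le2D$. By Lemma 6, the origin is $1$-safe.

The next lemma is the key step. A single correction makes the errors just before and just after a vector is placed both safe.

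**Lemma 7.** Let $1\le l\le L+1$. Suppose $z,\,z+a\in G_l$, where $a\in V_{l-1}$ and $\|a\|_*\le\sigma$. There is $u\in V_l$ such that $z+u+g$ and $z+a+u+g$ are $l$-safe for every $g\in V_l$ with $\|g\|_*\le\sigma$.

*Proof.* Let $c$ and $c'$ be the $l$-centers of $z$ and $z+a$. The statement is unchanged when $(z,a)$ is replaced by $(z+a,-a)$, so assume $F_l(c')\le F_l(c)$. Since $c'-c\in a+V_l$, convexity gives
$$\langle\nabla F_l(c),a\rangle=\langle\nabla F_l(c),c'-c\rangle\le F_l(c')-F_l(c)\le0 .$$

Take $u=c-z$, and let $g,h\in V_l$ have seminorm at most $\sigma$. The points $c+g+h$ and $c+a+g+h$ lie in $G_l$, because $G_l+V_l=G_l$. They lie in every $G_k$ with $k>l$ by Lemma 6, applied to $g+h$ and to $a+g+h$. ∎

Such corrections can be realized by actual sets of vectors.

**Lemma 8.** Let $1\le l\le L+1$ and $t\in[\delta_l,1-\delta_l]$. Let $A\subseteq J$ contain only indices of level below $l$, and let $z\in E(t,A)+V_l$ be $l$-safe. There is a set $A'$ of indices of level at least $l$, $t$-regular on each lane of those levels, such that
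$$E(t,A\cup A')=z+g,\qquad g\in V_l,\quad\|g\|_*\le\sigma .$$

*Proof.* Let $z_0$ be the contribution to $E(t,A)$ of the levels below $l$. Write $z-z_0=\sum u_\Lambda$, with $u_\Lambda\in U_\Lambda$, over the lanes of level at least $l$. In the private coordinates of $\Lambda$, the vectors $u_\Lambda$ and $z$ agree. By (6), these coordinates lie in $[-d,d]$.

Apply Lemma 5 to each of these lanes, and round the resulting fractional selections together by (R). Rounding preserves regularity. For $l=L+1$, take $A'=\emptyset$. ∎

### 3.4 Assigning the times

An *$l$-cut* is a pair $(t,S)$ such that $E(t,S)$ is $l$-safe and $S$ is $t$-regular on every lane of level at least $l$.

An *$l$-chain* is a sequence of $l$-cuts from $(0,\emptyset)$ to $(1,J)$. Consecutive cuts $(t,S)$ and $(t',S')$ must satisfy $S\subseteq S'$ and form one of the following:

- a *jump*: $t'=t$, and $S'\setminus S$ is a single index of level below $l$;
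- a *gap*: $t'-t\ge\min\{1,\delta_l\}$, and $S'\setminus S$ contains only indices of level at least $l$.

The two cuts $(0,\emptyset)$ and $(1,J)$ have error zero, so they form a $1$-chain. For $l\le L$, we refine an $l$-chain to an $(l+1)$-chain in two steps.

**Step 1: subdivide the gaps.** Divide each gap into equal parts, called *cells*, of length in $[\min\{1,\delta_l\},2\delta_l)$. Gaps shorter than $2\delta_l$ are left whole. Each new division point $t$ is at distance at least $\delta_l$ from its neighbors.

The sets at the two ends of the gap have the same part $A$ in the levels below $l$. Let $z$ be the linear interpolation, at time $t$, of the errors at the two ends. Then $z\in G_l$ by convexity, and $z\in E(t,A)+V_l$.

Apply Lemma 7 with $a=0$, and then Lemma 8 to the $l$-safe point $z+u$. This gives an $l$-cut at $t$ whose part below level $l$ is $A$. By (4), the sets remain nested.

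**Step 2: place the vectors of level $l$.** Consider a cell with end cuts $(t,S)$ and $(t',S')$. In a lane $\Lambda$ of level $l$, regularity confines $S'\setminus S$ to the blocks numbered in
$$(tn_\Lambda-W,\ t'n_\Lambda+W]. \tag{7}$$
Since $n_\Lambda<Q^{s_l+1}$, there are at most $4WQ+2W+1\le5WQ$ such blocks. Hence the number $N$ of level-$l$ indices in $S'\setminus S$ satisfies
$$N\le5WQ(d+1)(d^2+1)<Q^2 .$$

If $N=0$, leave the cell unchanged. Otherwise order these indices as $j_1,\dots,j_N$ by (O), and put
$$\theta_r=\frac r{N+1},\qquad t_r=t+\theta_r(t'-t)\qquad(1\le r\le N).$$
In either case, consecutive times among $t,t_1,\dots,t_N,t'$ differ by at least
$$\min\{1,\delta_l\}\,Q^{-2}\ge Q^{-s_l-2}\ge\delta_{l+1}. \tag{8}$$

Let $A_r$ consist of $j_1,\dots,j_{r-1}$ and the indices of $S$ of level at most $l$. Define
$$h_r=\sum_{k<r}a_{j_k}-\theta_r\sum_{k\le N}a_{j_k},\qquad z_r=(1-\theta_r)E(t,S)+\theta_rE(t',S')+h_r .$$
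The first two terms of $z_r$ add up to $E(t_r,S)+\theta_r\sum_{j\in S'\setminus S}a_j$. It follows that
$$z_r\in E(t_r,A_r)+V_{l+1}.$$

The sum of those two terms is also $l$-safe, by convexity. Both $h_r$ and $h_r+a_{j_r}$ lie in $V_l$. Since $\frac{r-1}N\le\theta_r\le\frac rN$ and $\|a_j\|_*\le2$, (O) shows that both have seminorm at most $\sigma$. The definition of $l$-safety therefore gives
$$z_r,\ z_r+a_{j_r}\in G_{l+1}.$$

Apply Lemma 7 at level $l+1$, with $z=z_r$ and $a=a_{j_r}$. Then apply Lemma 8 at level $l+1$ to $t_r$, $A_r$ and $z_r+u$. We obtain a set $A'_r$ such that both
$$(t_r,\ A_r\cup A'_r)\qquad\text{and}\qquad(t_r,\ A_r\cup\{j_r\}\cup A'_r)$$
are $(l+1)$-cuts. Insert them as a jump.

The old cuts are also $(l+1)$-cuts. Across each new gap, the two sets agree in all levels up to $l$. In the higher levels they are nested, by (4) and (8). We have obtained an $(l+1)$-chain.

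### 3.5 Conclusion

In the final $(L+1)$-chain, the set does not change across a gap. Let $\tau_j$ be the time of the jump that adds $j$. These times are distinct and lie in $(0,1)$, because each jump was inserted in the interior of a gap.

Put $S(t)=\{j\in J:\tau_j\le t\}$. For each $t$, the error $E(t,S(t))$ is a convex combination of the errors at the two ends of a gap. By (6),
$$\|E(t,S(t))\|_\infty\le K .$$

It remains to delete the dummies. Let $\Lambda$ have level $l$. Every time $t$ lies in a cell of stage $l$. The sets $S(t)\cap\Lambda$ and $\Lambda[\lfloor tn_\Lambda\rfloor]$ differ only in the at most $5WQ$ blocks (7) of that cell. By (3), the dummies of $\Lambda$ contribute at most $\varepsilon(12d^2+1+5WQ)$ to any original coordinate of the error. Over all lanes, this is $2^{-d}d^{O(1)}\le1$.

Superimpose the three families, keep only the original coordinates, and delete the dummies. The error is at most $3K+1$, and at most three vectors share a time. This proves Theorem 2. ∎

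## 4. Proof of Theorem 1

Scale time so that $p=1$. As in Sevastyanov's method, we pipeline the operations of each job.

### 4.1 Release times that follow the fluid

Suppose first that every operation has been assigned to a machine, and that all machine loads are at most $T$, where $T>0$. Let $p_{jhM}$ be the processing time of operation $h$ of job $j$ if that operation exists and is assigned to $M$, and zero otherwise. Put $\ell_{jM}=\sum_hp_{jhM}$. Then
$$\sum_{h,M}p_{jhM}^2\le H,\qquad\sum_M\ell_{jM}^2\le\kappa H. \tag{9}$$

Given a spacing $\Delta\ge1$ and numbers $r_j$, release operation $h$ of job $j$ at time $r_j+(h-1)\Delta$. Let $A_M(t)$ be the work released to $M$ up to and including time $t$. Its fluid counterpart is
$$\bar A_M(t)=\sum_{j,h}p_{jhM}\,\phi\big(t-(h-1)\Delta\big),$$
where $\phi$ is the distribution function of the uniform law on $[0,T]$. The function $\bar A_M$ is $1$-Lipschitz.

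**Lemma 9.** There are $r_j\in(0,T]$ such that $|A_M(t)-\bar A_M(t)|\le\beta$ for all $M$ and $t$, where
$$\beta=O\big(\sqrt{\kappa H}\log^{3/2}(2mH\Delta)\big).$$

*Proof.* We first choose batches, and then times within each batch.

*Batches.* Apply Theorem 2, after scaling by (9), to the vectors
$$\big((p_{jhM})_{h,M},\ (\ell_{jM})_M\big)\in\mathbb R^{m(H+1)}.$$
We obtain times $\tau_j$ with error at most $\beta_1=O(\sqrt{\kappa H}\log^{3/2}(2mH))$.

Put $w_0=H^2\Delta$ and $N=\lceil T/w_0\rceil$. Cut $(0,T]$ into $N$ left-open intervals of length $w=T/N\le w_0$. If $N>1$, then $w\ge w_0/2$. The jobs whose values $T\tau_j$ fall in one interval form a *batch*. Let $Y_j$ be uniform on the interval of job $j$, and define
$$f_{hM}(t)=\sum_jp_{jhM}\big(\Pr[Y_j\le t]-\phi(t)\big).$$

These functions vanish outside $[0,T]$ and are linear between multiples of $w$. At those multiples, the choice of the $\tau_j$ gives
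$$|f_{hM}|\le\beta_1\qquad\text{and}\qquad\Big|\sum_hf_{hM}\Big|\le\beta_1 .$$
So both bounds hold everywhere. Each $f_{hM}$ is $(4\beta_1/w_0)$-Lipschitz; when $N=1$, it is identically zero. Hence, for the random releases $r_j=Y_j$,
$$|\mathbb EA_M(t)-\bar A_M(t)|=\Big|\sum_hf_{hM}\big(t-(h-1)\Delta\big)\Big|\le\beta_1+H^2\Delta\,\frac{4\beta_1}{w_0}=5\beta_1 . \tag{10}$$

*Times within a batch.* Fix a batch with interval $(\alpha,\alpha+w]$. All its values $\lceil Y_j+(h-1)\Delta\rceil$ lie in a set $I$ of $2^k$ consecutive integers, with $k=O(\log(2H\Delta))$.

Let the random vector $X_j$ have one coordinate for each machine $M$ and each dyadic subinterval of $I$. This coordinate is the work of job $j$ on $M$ whose rounded-up release time lies in that subinterval. There are $k+1$ dyadic lengths, so (9) gives $\|X_j\|_2^2\le(k+1)\kappa H$.

Every initial segment of $I$ is a disjoint union of at most $k+1$ dyadic intervals. So the work released by this batch to a given machine by a given integer time is either zero or one of $m2^k$ linear functionals of $\sum_jX_j$. Each functional has Euclidean norm at most $\sqrt{k+1}$. By Lemma 4(a), we can choose values $r_j$ of the $Y_j$ so that all these quantities differ from their expectations by at most
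$$\beta_2=O\Big((k+1)\sqrt{\kappa H}\sqrt{\log(m2^{k+1})}\Big).$$

The deviation caused by this batch vanishes outside $(\alpha,\ \alpha+w+(H-1)\Delta)$. If $N>1$, then $(H-1)\Delta\le w_0/2\le w$. So at most two batches contribute at any time. Together with (10), this gives the bound $5\beta_1+2\beta_2$ at integer times.

Since $A_M$ is monotone and $\bar A_M$ is $1$-Lipschitz, the bound $\beta=5\beta_1+2\beta_2+1$ holds at all times. ∎

The bound $\beta$ grows only polylogarithmically in $\Delta$. We may therefore fix
$$\Delta=O\big(\sqrt{\kappa H}\log^{3/2}(2mH)\big)\qquad\text{with}\qquad\Delta\ge4\beta+2 .$$

### 4.2 From release times to a schedule

Suppose the work released to a machine in every interval $[s,t]$ is at most $t-s+\beta'$. Order its operations by release time, writing $\preceq$ for this order. Let $r_o$ and $p_o$ be the release time and length of operation $o$. Use the first-in-first-out completion times, given by Loynes's formula [16]:
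$$c_o=\sup_{o'\preceq o}\Big(r_{o'}+\sum_{o'\preceq o''\preceq o}p_{o''}\Big). \tag{11}$$

Then $r_o+p_o\le c_o\le r_o+\beta'$. Also, $c_o-p_o$ is at least the completion time of the preceding operation. Thus the machine processes every $o$ within $[r_o,r_o+\beta']$, without overlaps. If $\beta'\le\Delta$ on all machines, the precedence constraints hold as well.

### 4.3 Part (a) with $\Gamma(m)$

Assume $\nu\ne0$. Spread an optimal solution of (1) evenly over the copies of each type and apply (LST). All loads are then at most $T=\rho_F(\nu)+1$.

By Lemma 9, the hypothesis of §4.2 holds with $\beta'=2\beta$. Job $j$ is processed within $[r_j,r_j+H\Delta]$. The makespan is therefore at most
$$\rho_F(\nu)+1+H\Delta\le\rho_F(\nu)+\Gamma(m).$$

### 4.4 Part (a) with $\Gamma(R)$

Add slack variables to (1) and take a basic optimal solution. It has at most $RH+m$ positive variables. Each machine accounts for at least one of them: an allocation variable, or its slack if the machine is unused. So at most $RH$ machines serve two or more pairs $(i,h)$.

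Discard the unused machines. For each $(i,h)$, merge the machines that serve only this pair, if there are any, into one *pool*. Treat the pool as a single machine with processing time
$$p^*=\Big(\sum_{M\text{ in the pool}}\frac1{p_{i,h}(M)}\Big)^{-1}\le1 .$$
Since $x_{i,h,M}\le\rho_F(\nu)/p_{i,h}(M)$, the fractional load of the pool is at most $\rho_F(\nu)$.

The new shop has at most $2RH$ machines, and $\kappa$ has not increased. Apply (LST) and Lemma 9 to it, now with $\Delta=O(\sqrt{\kappa H}\log^{3/2}(2RH))$. Schedule the unmerged machines as in §4.3.

It remains to return the operations of each pool to its real machines. Divide the time axis of each such machine $M$ into consecutive slots of length $p_{i,h}(M)$. At most $(t-s+2\beta)/p^*$ operations are released to the pool during $[s,t]$. For $s\ge0$, the number of slots starting in $[s,t+2\beta+1]$ is at least
$$\sum_M\Big\lfloor\frac{t-s+2\beta+1}{p_{i,h}(M)}\Big\rfloor\ge\frac{t-s+2\beta}{p^*}.$$

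Any union of windows $[r_o,r_o+2\beta+1]$ is a disjoint union of intervals of this form. By Hall's theorem, each operation can be given its own slot starting in its window. It then finishes by $r_o+2\beta+2\le r_o+\Delta$. The makespan is again at most $\rho_F(\nu)+1+H\Delta$, which completes the proof of (a).

### 4.5 Part (b)

Assign the operations of $yb$ jobs to machines according to the integer counts $yx$. The loads are at most $T=y\rho_F(b)$, and $T\ge\Gamma(m)\ge H\Delta$. Take the releases of Lemma 9 and repeat them with period $T$.

For one period, $A_M-\bar A_M$ vanishes outside $(0,2T)$. So at most two of its translates are nonzero at any time. Moreover,
$$\sum_{k\in\mathbb Z}\big(\phi(t-kT)-\phi(s-kT)\big)=\frac{t-s}T .$$
Hence the work released to any machine during $[s,t]$ is at most $t-s+4\beta$.

Break ties periodically and use (11). The resulting schedule is feasible and $T$-periodic. Every job finishes within $H\Delta\le\Gamma(m)$ of its first release. ∎

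## 5. Proof of Theorem 3

**Upper bound.** In a flow shop, $H=m$ and $\kappa=1$. If ties are broken by job index, the schedule of §4.3 processes the jobs in the order of the $r_j$ on every machine. So it is a permutation schedule.

**Lower bound.** Let $d$ be the largest even integer with $2d+1\le m$. Put $n=2\lfloor\eta d\rfloor$ for a small absolute constant $\eta>0$. For large $d$, there is a matrix $Z\in\{\pm1\}^{d\times n}$ with
$$\|Zx\|_1\ge\frac d{32}\|x\|_2\qquad\text{for all }x\in\mathbb R^n. \tag{12}$$

This is a standard estimate of Kashin type [13], and we recall the argument. Choose the entries independently at random and fix a unit vector $x$. The Paley–Zygmund inequality gives $\Pr[|(Zx)_i|\ge\frac12]\ge\frac3{16}$. By Hoeffding's inequality, $\|Zx\|_1\ge d/16$ except with probability $e^{-d/128}$.

With probability at least $\frac12$, the operator norm of $Z$ is at most $C'\sqrt d$ for an absolute $C'$ [19, Theorem 4.4.5]. In that case $\|Zx\|_1\le C'd\|x\|_2$ for all $x$. The unit sphere has a $\frac1{32C'}$-net of size at most $(1+64C')^n$. For small $\eta$, a union bound over this net proves (12).

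Let $Z_j$ be the columns of $Z$ and $\bar Z$ their mean. Put $v_j=(Z_j-\bar Z)/2\in[-1,1]^d$. A job of type $j$ takes time $2+v_{j,i}$ on machine $2i$, for $1\le i\le d$, and time $2$ on every other machine. Take $d/2$ copies of each of the $n$ types. Every machine has load $nd$, and $p\le3$.

Fix any job order, and cut it into $d$ consecutive groups of $n/2$ jobs. Let $s_w$ be the sum of the vectors $v_j$ over group $w$. If $x\in\mathbb Z^n$ counts the types in that group, then $s_w=\frac12Z(x-\frac12\mathbf 1)$. Every entry of $x-\frac12\mathbf 1$ has absolute value at least $\frac12$. So (12) gives
$$\|s_w\|_1\ge d\sqrt n/128 .$$

Since $\sum_ws_w=0$, the positive entries of the $d\times d$ array $(s_{w,i})$ sum to at least $d^2\sqrt n/256$. The array has $2d-1$ diagonals. On one of them, say $i=w+k$, the positive entries sum to at least $d\sqrt n/512$.

For every job of group $w$, put $i=w+k$ and select its operation on the following machine:

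- machine $1$, if $i<1$;
- machine $2i$, if $1\le i\le d$ and $s_{w,i}>0$;
- machine $2i-1$, if $1\le i\le d$ and $s_{w,i}\le0$;
- machine $2d+1$, if $i>d$.

The selected machine indices are nondecreasing along the job order. In a permutation schedule, the selected operations are therefore disjoint in time. Their total length is at least $nd+d\sqrt n/512$. Hence $g(m)\ge d\sqrt n/1536=\Omega(m^{3/2})$. ∎
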